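\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[Stability of the Vacuum Boundary of Gaseous Stars]{Global-in-Time Stability of the Vacuum Boundary of Gaseous Stars for the Compressible Euler--Riesz Equations with General Pressure Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

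\begin{abstract}
A gaseous star that minimizes the free energy is known to be stable in the energy norm. This gives no control of its radius, and no pointwise control of its density or velocity. We prove that, under spherically symmetric perturbations, such a star is stable for all time as a body with a free boundary, although the gas is inviscid and may develop shocks. For small perturbations, global entropy solutions exist and no mass is ever ejected. The vacuum boundary and every mass shell stay close to their equilibrium positions, and away from the centre the Riemann invariants stay in a small neighbourhood of their equilibrium range. In the core of the star the perturbation only needs to have small energy. The result covers general pressure laws and Riesz potentials. It is new for the Euler--Poisson equations, where it applies to the Lane--Emden stars with $\frac43<\gamma<3$ and to all white dwarfs below the Chandrasekhar mass. The proof combines a Moser iteration for Lax entropies, localized in the mass variable, with a barrier at the vacuum boundary.
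\end{abstract}
\maketitle

\section{Introduction}

We study the attractive compressible Euler--Riesz equations (CEREs) in $\R^n$, $n\ge2$:
\begin{equation}\label{CERE}
\begin{cases}
\partial_t\rho+\dv\mathcal M=0,\\[1mm]
\partial_t\mathcal M+\dv\Big(\dfrac{\mathcal M\otimes\mathcal M}{\rho}\Big)+\nabla p(\rho)+\rho\nabla\Phi_\alpha*\rho=\boldsymbol 0.
\end{cases}
\end{equation}
Here $\rho\geq0$ is the density, $\mathcal M$ is the momentum, and $\Phi_\alpha(x)=-|x|^{-\alpha}/\alpha$ with $0<\alpha<n-1$. For $\alpha=n-2$, these are the compressible Euler--Poisson equations (CEPEs) of a self-gravitating gas. The main examples of pressure laws are the polytropic law $p=a_0\rho^\gamma$ and the white dwarf law
\begin{equation}\label{WD}
p(\rho)=a_1\int_0^{a_2\rho^{1/3}}\frac{s^4}{\sqrt{a_3+s^2}}\dd s,\qquad a_1,a_2,a_3>0 .
\end{equation}
The compactly supported steady states of \eqref{CERE} model gaseous stars.

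Two different notions are used to discuss their stability. The stability theorems are variational, and they say that the solution stays close to the star in the energy norm. Such theorems were proved for CEPEs by Rein \cite{Rein}, Luo--Smoller \cite{LS}, and Lin--Wang--Zhu \cite{LWZ}. For CEREs they are due to Carrillo--Charles--Chen--Yuan \cite{CCCY1,CCCY2}, who also constructed global finite-energy solutions with spherical symmetry, following \cite{CHWY,CHLWW}. On the other hand, the instability theorems of Deng--Liu--Yang--Yao \cite{DLYY}, Cheng--Cheng--Lin \cite{CCL}, and \cite{CCCY2} say that the radius of the support is unbounded in time. See \cite{Jang14,LinWu} for instability in weighted norms.

These two notions are not complementary. The energy norm does not detect a small amount of gas that escapes to infinity, so a star could be stable in the first sense and unstable in the second. This leaves a basic question: \emph{does a stable star keep its size after a small perturbation?} For viscous gases, the stability of the vacuum boundary is known; see Luo--Xin--Zeng \cite{LXZ}, and \cite{CDWZ} for Riesz potentials. For inviscid gases, classical solutions near a star have been followed on long but finite time intervals \cite{Jang16}. To our knowledge, it was not known whether the radius stays bounded for all time, even for the Lane--Emden stars of CEPEs. Nor was it known whether the density and the velocity stay bounded uniformly in time in any part of the star.

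There are three difficulties. First, shocks are expected to form, so one has to work with weak solutions. Second, sound waves are trapped in the star and return to the surface again and again. Each time they are amplified as the density drops to zero, and no decay is available to sum their effects. In particular, the relative entropy estimate of \cite{CCCY2} is limited to finite time intervals. Third, between two returns the waves focus at the centre, where no maximum principle is available. The known invariant regions for spherically symmetric flows concern the exterior of a ball or outgoing data \cite{Tsuge,HLY}, and for general data one has the finite-energy theory \cite{LW,CHWY,CHLWW}.

In this paper, we answer the question affirmatively for spherically symmetric perturbations, in the setting of \cite{CCCY2}; see Theorem \ref{main}. The boundary of the star and all its mass shells stay close to equilibrium for all time, and a pointwise estimate holds away from the centre. Inside a smaller ball, the perturbation only needs to have small energy. Thus an explosion in the core, whatever its amplitude, ejects no mass unless its energy exceeds a positive threshold. We also show that energy stability implies this stronger stability for every star, whether or not it is a minimizer; see Theorem \ref{upgrade}.

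The idea of the proof is that a wave of large amplitude and small energy cannot cross a layer of positive mass. We measure amplitudes with the exponential entropies of Lax \cite{Lax}, and we cut them off in the mass variable. The flux through such a cut is proportional to the pressure. By genuine nonlinearity, two Lax entropies with neighbouring exponents travel at different speeds. An interaction inequality then bounds the flux at exponent $2N$ by the square of the flux at exponent $N$. Fast streams of rarefied gas are not seen by the pressure, and we control them by tilting the weight in the radial variable. The tilt also produces a damping term, which makes all estimates uniform in time. A Moser iteration gives a pointwise bound below the surface, and a barrier that uses the positivity of the surface gravity confines the gas above it.

Several ingredients are borrowed. The interaction inequality goes back to Bony \cite{Bony} and to the div--curl lemma; see \cite{GP} for its use in regularity theory. Iterations of De Giorgi type were applied to scalar conservation laws by Silvestre \cite{Sil}. The closest result for systems that we know is due to Golding \cite{Gol}, who proved such a lemma for the Riemann invariants of bounded planar flows with $\gamma=3$; see also \cite{AMT} for $2\times2$ systems. Lax \cite{Lax} used his entropies to derive maximum principles, and barriers depending on the radius appear in \cite{Tsuge,HLY}. The cubic estimate in the existence proof is that of \cite{LPT,LW}.

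The paper is organized as follows. Section \ref{s2} states the main theorems. Section \ref{s3} contains the entropy analysis. In Section \ref{s4}, we prove the uniform estimates in the interior of the star, and in Section \ref{s5} the stability of the vacuum boundary. Section \ref{s6} constructs the entropy solutions. Two auxiliary inequalities are proved in the appendix.

\section{Preliminaries and Main Theorems}\label{s2}

\subsection{Pressure Laws and Steady States}
As in \cite{CCCY2,CHLWW}, we assume that $p\in C^4(0,\infty)$ and
\begin{equation}\label{P1}
p'(\rho)>0,\qquad 2p'(\rho)+\rho p''(\rho)>0\qquad\text{for }\rho>0 .
\end{equation}
We also assume that there are $\kappa_1,\kappa_2,\ve_0>0$ such that, for $0\le j\le4$,
\begin{equation}\label{P2}
\begin{aligned}
p&=\kappa_1\rho^{\gamma_1}(1+\mathcal P_1(\rho)),& |\mathcal P_1^{(j)}|&\le C\rho^{\gamma_1-1-j}&&\text{for small }\rho,\\
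p&=\kappa_2\rho^{\gamma_2}(1+\mathcal P_2(\rho)),& |\mathcal P_2^{(j)}|&\le C\rho^{-\ve_0-j}&&\text{for large }\rho,
\end{aligned}
\end{equation}
where
\begin{equation}\label{P3}
\tfrac{n+\alpha}{n}<\gamma_1<3,\qquad \tfrac{n+\alpha}{n}\le\gamma_2\le\gamma_1,\qquad \gamma_2(n-1-\alpha)>1 .
\end{equation}
The last condition is automatic for $\alpha\le n-2$. These assumptions are in force throughout. Set
\[
c=\sqrt{p'(\rho)},\qquad \sigma=\int_0^\rho\frac{c(s)}{s}\dd s,\qquad e=\int_0^\rho\frac{p(s)}{s^2}\dd s,\qquad h=\rho e .
\]
We often use $\sigma\in[0,\infty)$ as the variable in place of $\rho$. Let
\[
b(\sigma):=\frac{\mathrm d}{\mathrm d\sigma}\log(\rho c)=\frac{2p'+\rho p''}{2cp'} .
\]
Write $\simeq$ for equality up to positive constant factors. By \eqref{P1}--\eqref{P2}, there are $b_0>0$ and $b_1\ge1$ such that
\begin{equation}\label{equiv}
c\simeq\sigma,\qquad p\simeq h\simeq\rho h'\simeq\rho\sigma^2,\qquad \rho+h\simeq\rho+\rho^{\gamma_2},\qquad b_0\le\sigma b(\sigma)\le b_1 .
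\end{equation}
Moreover, $c/\sigma\to\frac{\gamma_1-1}2\in(0,1)$ as $\rho\to0$.

\begin{definition}
A \emph{star} of radius $R$ is a continuous, radially nonincreasing function $\bar\rho\ge0$ with $\{\bar\rho>0\}=B_R$ such that $h'(\bar\rho)=(-\Phi_\alpha*\bar\rho-\mu)_+$ for some constant $\mu$.
\end{definition}

The free energy is
\[
\G(\varrho)=\int_{\R^n}\Big(h(\varrho)+\frac12\varrho\,\Phi_\alpha*\varrho\Big)\dd x .
\]
Let $C_*$ be the best constant in
\[
\iint\frac{\varrho(x)\varrho(y)}{|x-y|^{\alpha}}\dd x\dd y\le C_*\|\varrho\|_{L^1}^{\frac{n-\alpha}n}\int\varrho^{\frac{n+\alpha}n}\dd x .
\]
Put $M_{\rm c}=(2n\kappa_2/C_*)^{\frac n{n-\alpha}}$ if $\gamma_2=\frac{n+\alpha}n$, and $M_{\rm c}=\infty$ otherwise. For \eqref{WD} in $\R^3$, this is the Chandrasekhar mass. We use the following consequence of concentration-compactness; see \cite[Theorem II.2 and Corollary II.1]{Lions} and \cite[\S5.1]{CCCY2}.

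\begin{itemize}
\item[(V)] Let $0<M<M_{\rm c}$. Every minimizing sequence of $\G$ among densities of mass $M$ has a subsequence that converges, after translations, to a minimizer in $L^1\cap L^{\frac{n+\alpha}n}(\R^n)$.
\end{itemize}

\subsection{Entropy Solutions with Spherical Symmetry}
Let $r=|x|$ and $\mathcal M=\rho u\,x/r$, with the convention that $u=0$ where $\rho=0$. Let $A=A(r)$ be the area of the sphere of radius $r$. Then \eqref{CERE} becomes
\begin{equation}\label{rad}
(A\rho)_t+(A\rho u)_r=0,\qquad (A\rho u)_t+\big(A(\rho u^2+p)\big)_r=A'p-A\rho g,
\end{equation}
where $g=\partial_r\Phi_\alpha*\rho$. The total energy is $E(\rho,u)=\frac12\int_0^\infty A\rho u^2\dd r+\G(\rho)$. The Riemann invariants are $w=u+\sigma$ and $z=u-\sigma$, and we write
\[
Z:=\max\{w,-z\}=|u|+\sigma .
\]

For $\nu>0$, let $\phi_\nu(\sigma)$ be the solution of
\begin{equation}\label{ode}
(\rho c\,\phi_\nu')'=\nu^2\rho c\,\phi_\nu,\qquad \phi_\nu(0)=1,\quad\phi_\nu'(0)=0,
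\end{equation}
and put $y_\nu=\phi_\nu'/(\nu\phi_\nu)$. The \emph{Lax entropy pairs} are
\[
\eta^\pm_\nu=\rho\,\mathrm e^{\pm\nu u}\phi_\nu,\qquad q^\pm_\nu=(u\pm cy_\nu)\,\eta_\nu^\pm .
\]
They are convex weak entropy pairs; see \S\ref{s61}. The corresponding entropy inequalities for \eqref{rad} are
\begin{equation}\label{lax}
(A\eta_\nu^\pm)_t+(Aq_\nu^\pm)_r\le\nu A\eta^\pm_\nu\Big(\frac{n-1}{r}\,cy_\nu\big(\pm\nu^{-1}-u\big)\mp g\Big),
\end{equation}
with equality for smooth solutions. Finally, the \emph{enclosed mass} is
\[
m(t,r)=\int_0^rA(s)\rho(t,s)\dd s .
\]

\begin{definition}\label{def}
Let $(\rho_0,u_0)$ be bounded, compactly supported radial data of mass $M$. A pair $(\rho,u)$ is a \emph{global entropy solution} if the following conditions hold.
\begin{enumerate}
\item[(a)] For a.e.\ $t>0$, the mass is $M$ and $E(\rho,u)(t)\le E(\rho_0,u_0)$. Moreover,
\begin{equation}\label{K}
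\mathcal K:=\esssup_{t>0}\int_0^\infty A\rho(1+u^2+\sigma^2)\dd r<\infty .
\end{equation}
\item[(b)] Equations \eqref{rad} hold in the sense of distributions in $[0,\infty)\times(0,\infty)$, with the initial data $(\rho_0,u_0)$.
\item[(c)] $Z$ is bounded on $\{t\le T,\ m\ge m_0\}$ for all $T,m_0>0$.
\item[(d)] For all $\nu>0$, inequalities \eqref{lax} hold in the sense of distributions in $\{t\ge0,\ m>0\}$, with the initial data $(\rho_0,u_0)$.
\end{enumerate}
\end{definition}

By (a) and (b),
\begin{equation}\label{m}
m_r=A\rho,\qquad m_t=-A\rho u,\qquad m(t,r)\le C(\mathcal K)\,r^{n(1-1/\gamma_2)} .
\end{equation}
Thus $m$ is locally H\"older continuous in $r$, and Lipschitz in $t$ with values in $L^1$. We use its continuous representative, so that $\{m>0\}$ is relatively open. Condition (c) is qualitative: none of our estimates depends on the bound in it, and the solution may be unbounded at the centre.

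An entropy solution also solves \eqref{CERE} across the origin, with the interaction term in the symmetrized form $\frac12\iint\nabla\Phi_\alpha(x-y)\cdot(\boldsymbol\psi(x)-\boldsymbol\psi(y))\rho(x)\rho(y)$. Indeed, the spherical mean of the radial component of a smooth test field $\boldsymbol\psi$ is $O(r)$. It can therefore be cut off near the origin with bounded gradient, and the errors tend to zero by dominated convergence.

For $0<\mathsf m\le M$, the position of the mass shell $\mathsf m$ is
\[
r(t,\mathsf m)=\min\{r:\ m(t,r)\ge\mathsf m\}.
\]
In particular, $R(t)=r(t,M)$ is the radius of the support. We write $\bar m,\bar r,\bar\sigma,\bar g$ for the quantities associated with a star $\bar\rho$.

\subsection{Main Theorems}

\begin{theorem}[Stability of the Vacuum Boundary]\label{main}
Let $\bar\rho$ be a star of radius $R$ and mass $M<M_{\rm c}$. Suppose that, up to translation, it is the only minimizer of $\G$ with mass $M$. For any $r_*\in(0,R)$ and $\ve>0$, there exists $\delta>0$ with the following property. Let $(\rho_0,u_0)$ be bounded radial data of mass $M$ such that
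\begin{gather}
E(\rho_0,u_0)\le\G(\bar\rho)+\delta,\label{H1}\\
\rho_0=0\ \ \text{for } r>R+\delta,\qquad |u_0|+\sigma(\rho_0)\le\sigma(\bar\rho)+\delta\ \ \text{for } r\ge r_* .\label{H2}
\end{gather}
Then a global entropy solution exists. Every global entropy solution with these data satisfies
\begin{gather}
|r(t,\mathsf m)-\bar r(\mathsf m)|\le\ve\qquad\text{for all }t\ge0\text{ and }0<\mathsf m\le M,\label{C1}\\
|u|+\sigma(\rho)\le\sigma(\bar\rho)+\ve\qquad\text{a.e.\ in }(0,\infty)\times(r_*+\ve,\infty).\label{C2}
\end{gather}
In particular, $|R(t)-R|\le\ve$ for all $t\ge0$. Moreover, for each $m_0>0$, the density and the velocity are bounded on $\{m\ge m_0\}$ uniformly in time.
\end{theorem}

The number $\delta$ does not depend on the supremum of the data in $B_{r_*}$. The uniqueness hypothesis is the one made in \cite{CCCY2}, and it is known to hold in the main examples.

\begin{corollary}\label{cor}
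The conclusions of Theorem \ref{main} hold for the minimizer of $\G$ in each of the following cases:
\begin{enumerate}
\item[(i)] CEPEs in $\R^3$ with $p=a_0\rho^\gamma$, $\frac43<\gamma<3$, and any mass;
\item[(ii)] CEPEs in $\R^3$ with the white dwarf law \eqref{WD} and any mass below the Chandrasekhar mass;
\item[(iii)] CEREs with $p=a_0\rho^\gamma$, $\max\{\frac{n+\alpha}n,\frac1{n-1-\alpha}\}<\gamma<3$, and any mass, provided that $\alpha\ge n-2$ or $\gamma\ge2$.
\end{enumerate}
\end{corollary}

Indeed, in these cases the minimizer is a star and is unique up to translation. See \cite{LY} for (ii), and \cite{CHMV,CCH,CGHMV,DYY} for (i) and (iii).

The stability part of Theorem \ref{main} follows from the next result, which does not involve minimization.

\begin{theorem}[Energy Stability Implies Stability of the Boundary]\label{upgrade}
Let $\bar\rho$ be any star, of radius $R$ and mass $M$. For any $r_*\in(0,R)$ and $\ve>0$, there exists $\delta>0$ such that \eqref{C1}--\eqref{C2} hold for every global entropy solution of mass $M$ that satisfies \eqref{H2} and
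\begin{equation}\label{close}
\|\rho(t)-\bar\rho\|_{L^1(\R^n)}+\|\rho(t)-\bar\rho\|_{L^{\gamma_2}(\R^n)}+\int_0^\infty A\rho u^2(t)\dd r\le\delta\qquad\text{for a.e.\ }t>0.
\end{equation}
\end{theorem}

\begin{remark}
The lower bound on $\gamma$ in Corollary \ref{cor}(i) is sharp. For the polytropic law with $\gamma=\frac{n+\alpha}n$ and any star $\bar\rho$, the pair $\rho=\lambda^{-n}\bar\rho(x/\lambda)$, $u=\delta r/\lambda$, with $\lambda=1+\delta t$, is an exact solution whose radius is unbounded. For smaller $\gamma$, see \cite{CCL,CCCY2}.
\end{remark}

\begin{remark}
Estimate \eqref{C2} has the one-sided form of an invariant region, as does \eqref{H2}, which allows small pockets of vacuum. We do not prove a pointwise lower bound on the density, a pointwise bound at the centre, or any statement for nonradial perturbations.
\end{remark}

\section{Entropy Analysis}\label{s3}

\subsection{Lax Entropies}
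Since $\rho c$ is increasing, the integral form of \eqref{ode} is solved by Picard iteration, and $\phi_\nu,\phi_\nu'>0$ for $\sigma>0$. The function $y_\nu$ satisfies
\begin{equation}\label{ric}
y_\nu'=\nu(1-y_\nu^2)-by_\nu,\qquad y_\nu(0)=0 .
\end{equation}

\begin{lemma}\label{Lode}
There is $C=C(b_0,b_1)$ such that, for $\sigma>0$ and $0<\nu<\nu'\le2\nu$,
\begin{gather}
1-\frac{b_1}{\nu\sigma}\le y_\nu\le\min\{1,\nu\sigma\},\label{y}\\
C^{-1}(1+\nu\sigma)^{-b_1}\mathrm e^{\nu\sigma}\le\phi_\nu\le\mathrm e^{\nu\sigma},\label{phi}\\
y_{\nu'}-y_\nu\ge\frac{(\nu'-\nu)\sigma}{C(1+\nu\sigma)^2}.\label{gap}
\end{gather}
\end{lemma}

\begin{proof}
The function $x=1-y_\nu\le1$ satisfies $x(0)=1$ and $x'\ge\frac{b_0}{\sigma}(1-x)-2\nu x$. Hence $x$ increases wherever it is below the decreasing function $\frac{b_0}{b_0+2\nu\sigma}$, and therefore
\begin{equation}\label{1-y}
1-y_\nu\ge\frac{b_0}{b_0+2\nu\sigma}.
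\end{equation}
Together with $y_\nu'\le\nu$, this gives the upper bound in \eqref{y}. For $\nu\sigma\ge b_1$, the function $\underline y=1-\frac{b_1}{\nu\sigma}$ is a subsolution of \eqref{ric}, since
\[
\nu(1-\underline y^2)-b\underline y\ge\frac{b_1}\sigma\ge\frac{b_1}{\nu\sigma^2}=\underline y' .
\]
It vanishes at $\nu\sigma=b_1$, so the lower bound in \eqref{y} follows. Integrating $(\log\phi_\nu)'=\nu y_\nu$ gives \eqref{phi}.

The difference $\Delta=y_{\nu'}-y_\nu$ satisfies $\Delta(0)=0$ and
\[
\Delta'=(\nu'-\nu)(1-y_\nu^2)-\big(\nu'(y_{\nu'}+y_\nu)+b\big)\Delta .
\]
Thus $\Delta\ge0$, and $\Delta'\ge(\nu'-\nu)(1-y_\nu)-(4\nu+b_1/\sigma)\Delta$. We integrate over the interval of length $\frac{\sigma}{2(1+\nu\sigma)}$ that ends at $\sigma$. The coefficient of $\Delta$ has bounded integral on this interval, so \eqref{1-y} yields \eqref{gap}.
\end{proof}

\subsection{Weighted Entropy Inequalities}
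Our estimates must also apply to the approximate solutions of Section \ref{s6}, so we prove them in a slightly larger class. Let $g(t,r)$ be any function that is bounded on $\{r\ge r_0\}$ for every $r_0>0$. We call $(\rho,u)$ a \emph{flow with force $g$} if:
\begin{itemize}
\item it has mass $M$ and satisfies \eqref{K}, \eqref{m}, and Definition \ref{def}(c), and $m(0,\cdot)$ is the enclosed mass of $\rho_0$;
\item the momentum equation in \eqref{rad} and inequalities \eqref{lax} hold in $\{t\geq0,\ m>0\}$, with the initial data, and with $g$ replaced by $g-\fd$, where
\begin{equation}\label{d}
0\le\fd\le\frac{n-1}r\,c\,(-u-1)_+ .
\end{equation}
\end{itemize}
By Lemma \ref{force}, an entropy solution is a flow with force $\partial_r\Phi_\alpha*\rho$ and $\fd=0$.

A flow is locally bounded in $\{m>0\}$. Hence Lipschitz test functions are admissible there, and $m$ is locally Lipschitz there. For Lipschitz functions $k^\pm(t,r)$, set
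\[
X^\pm_\nu=\mathrm e^{\nu(\pm u-k^\pm)}\phi_\nu,\qquad B^\pm_\nu=A\rho X^\pm_\nu\,\big(1,\ u\pm cy_\nu\big).
\]
Multiplying \eqref{lax} by $\mathrm e^{-\nu k^\pm}$, we obtain
\begin{equation}\label{W}
\dv_{t,r}B_\nu^\pm\le\nu A\rho X_\nu^\pm\beta^\pm,
\end{equation}
where
\begin{equation}\label{beta}
\beta^\pm=\frac{n-1}r\,cy_\nu(\pm\nu^{-1}-u)\mp(g-\fd)-k^\pm_t-(u\pm cy_\nu)k^\pm_r .
\end{equation}
By \eqref{m}, \eqref{y}, and \eqref{equiv}, the flux through a mass shell satisfies
\begin{equation}\label{cut}
|B_\nu^\pm\cdot\nabla_{t,r}m|=A^2\rho^2cy_\nu X^\pm_\nu\le C\nu A^2\rho\,p\,X_\nu^\pm .
\end{equation}

\section{Uniform Estimates in the Interior of the Star}\label{s4}

In this section, $(\rho,u)$ is a flow with force $g$. We fix intervals $I=[m_1,m_2]\subset(0,M)$ and $J=[r_-,r_+]\subset(0,\infty)$, and numbers $\tau\in(0,\frac1{20}]$ and $K_*,g_*>0$, such that
\begin{equation}\label{set}
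\begin{aligned}
&m(t,r)\in I\ \Longrightarrow\ r\in J\quad\text{for all }t\geq 0,&\qquad&|g|\le g_*\quad\text{for }r\ge r_-,\\
&Z(0,\cdot)\le(1-4\tau)K_*\quad\text{on }J,&&16g_*|J|\le\tau K_*^2 .
\end{aligned}
\end{equation}
All constants depend only on $n,p,M,J,\tau,K_*,g_*$ and an upper bound for $\mathcal K$, unless stated otherwise. We also fix $T<\infty$, on which no constant depends.

For a closed interval $I'\subset I$, let $I'_s$ be the interval obtained by removing a piece of length $s$ from each end. Set
\[
\Sigma(I')=\esssup_{\{t<T,\ m\in I'\}}Z,\qquad
\langle f\rangle_{I'}=\sup_{t_0\ge0}\iint_{\{t_0<t<\min\{t_0+1,T\},\ m\in I'\}}f\,A\rho\dd r\dd t .
\]
Note that $\Sigma(I)<\infty$ by Definition \ref{def}(c).

\begin{lemma}\label{Lp}
There is a constant $P$ such that $\langle p\rangle_I\le P$.
\end{lemma}

\begin{proof}
We test the momentum equation with $\zeta(m)=(\min\{m,m_2\}-m_1)_+$. A cutoff at infinity is harmless by \eqref{K}. By \eqref{m},
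\[
\frac{\mathrm d}{\mathrm dt}\int A\rho u\,\zeta(m)\dd r=\int A^2\rho p\,\zeta'(m)\dd r+\int\big(A'p+A\rho\fd-A\rho g\big)\zeta(m)\dd r .
\]
The integral being differentiated is bounded by $M\mathcal K$. The last integral is at least $-g_*M^2$, because $r\geq r_-$ on the support of $\zeta(m)$. We integrate in time and use $A\ge A(r_-)$.
\end{proof}

The next lemma is the key estimate. Its constants are uniform in the amplitude $K$.

\begin{lemma}[Reduction of the Amplitude]\label{red}
There exists $\epsilon_1>0$ with the following property. Let $I'\subset I$, $K\ge K_*$, and $0<\ell\le1$. If
\[
\Sigma(I')\le K\qquad\text{and}\qquad\big\langle p\,\mathbf 1_{\{Z>(1-4\tau)K\}}\big\rangle_{I'}\le\epsilon_1K\ell^{16},
\]
then $\Sigma(I'_\ell)\le(1-\tau)K$.
\end{lemma}

\begin{proof}
Let $r_0$ be the midpoint of $J$ and $L=\tau/|J|$. Define
\[
k^\pm=K\big(1-3\tau\pm L(r-r_0)\big),\qquad v^\pm=\frac{\pm u+\sigma-k^\pm}K,\qquad v=\max\{v^+,v^-\}.
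\]
We work in the set $\{t<T,\ m\in I'\}$. There $1-\frac72\tau\le k^\pm/K\le1-\frac52\tau$ and $-2\le v^\pm\le4\tau$. Moreover, $v\le0$ wherever $Z\le(1-4\tau)K$, and in particular at $t=0$. It suffices to prove that $v\le\tau$ a.e.\ where $\rho>0$ and $m\in I'_\ell$. For $N\ge1$ and $I''\subset I'$, put
\[
\B_N(I'')=1+K^{-1}\langle p\,\mathrm e^{Nv}\rangle_{I''} .
\]
We divide the proof into four steps.

\smallskip\noindent
{\bf 1.} Let $\nu\in\{N/K,(N+1)/K\}$. By \eqref{phi}, $X^\pm_\nu\le\mathrm e^{\nu Kv^\pm}\le C\mathrm e^{Nv}$. We claim that, for $N\ge\max\{1,8/(LK_*)\}$,
\begin{equation}\label{cacc}
\dv B^\pm_\nu+A\rho X^\pm_\nu\le CN\,A\rho\big(1+|u|+\sigma+K^{-1}p\,\mathrm e^{Nv}\big).
\end{equation}
We have $k_r^\pm=\pm LK$, $\nu^{-1}\le K$, and $|u|\le K$. Therefore \eqref{beta} and \eqref{d} give
\[
\nu\beta^\pm+1\le\nu K\Big(C_1\sigma+\frac{g_*}K\mp Lu\Big)+1 .
\]
By \eqref{set}, $g_*/K\le LK/16$. Let $\epsilon=\min\{\frac14,\frac L{16C_1}\}$. There are three cases.

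\emph{Case 1: $\sigma\le\epsilon K$ and $\pm u\ge K/4$.} Then $\nu\beta^\pm+1\le-NLK/8+1\le0$.

\emph{Case 2: $\sigma\le\epsilon K$ and $\pm u<K/4$.} Then $v^\pm\le0$, so $X_\nu^\pm\le1$. Also $\nu\beta^\pm+1\le CN(1+|u|+\sigma)$.

\emph{Case 3: $\sigma>\epsilon K$.} Then $\rho$ is bounded below, since $K\ge K_*$. Hence $K^2\le Cp$ by \eqref{equiv}, and $\nu\beta^\pm+1\le CNK\le CNp/K$.

In each case, \eqref{cacc} follows from \eqref{W}.

\smallskip\noindent
{\bf 2.} Let $I''\subset I'$, $0<s\le1$, and $t_0\in[0,T)$. Choose a Lipschitz function $\zeta$ supported in $I''$, with $0\le\zeta\le1$, $\zeta=1$ on $I''_s$, and $|\zeta'|\le1/s$. Let $\chi(t)\in[0,1]$ be nonincreasing and Lipschitz, and zero for $t$ near $T$ and beyond. Put
\[
\varphi=\zeta(m)\,\chi(t)\,\mathrm e^{-|t-t_0|},
\]
and extend $\varphi B^\pm_\nu$ by zero to $\R^2$. This field is bounded and has compact support. We bound its divergence from above.

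The derivative of $\chi(t)\mathrm e^{-|t-t_0|}$ contributes at most $\varphi A\rho X_\nu^\pm$, which is the second term on the left of \eqref{cacc}. By \eqref{cut}, the derivative of $\zeta(m)$ contributes at most
\[
CNs^{-1}\mathrm e^{-|t-t_0|}A\rho\,K^{-1}p\,\mathrm e^{Nv}\,\mathbf 1_{\{t<T,\ m\in I''\}} .
\]
The initial data contribute a measure of mass at most $M$, since $X^\pm_\nu\le1$ at $t=0$. Using \eqref{cacc} and \eqref{K}, and summing over time intervals of unit length, we find a nonnegative measure $f$ such that
\begin{equation}\label{divb}
\dv(\varphi B^\pm_\nu)\le f,\qquad\|f\|\le CNs^{-1}\B_N(I'').
\end{equation}

\smallskip\noindent
{\bf 3.} Now let $\nu=N/K$ and $\nu'=(N+1)/K$. For each choice of the sign,
\[
\pm\det(B^\pm_\nu,B^\pm_{\nu'})=A^2\rho^2c\,X^\pm_\nu X^\pm_{\nu'}\,(y_{\nu'}-y_\nu).
\]
Since $\nu\sigma\le N$ and $v^\pm\ge-2$, estimates \eqref{phi}, \eqref{gap}, and \eqref{equiv} show that this is at least
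\[
C^{-1}N^{-2-2b_1}A\rho\,K^{-1}p\,\mathrm e^{2Nv^\pm}.
\]
We apply Lemma \ref{bony} to $\varphi B^\pm_\nu$ and $\varphi B^\pm_{\nu'}$, use \eqref{divb}, and add the results for the two signs. We then let $\chi$ increase to $\mathbf 1_{\{t<T\}}$ and take the supremum over $t_0$. With $b_2=4+2b_1$, this gives
\begin{equation}\label{rec}
\B_{2N}(I''_s)\le CN^{b_2}s^{-2}\,\B_N(I'')^2 .
\end{equation}

\smallskip\noindent
{\bf 4.} We iterate \eqref{rec} with the exponents $2^jN$ and the widths $s=2^{-j-1}\ell$, $j\ge0$. Taking logarithms and summing, we obtain
\[
2^{-j}\log\B_{2^jN}(I'_\ell)\le\log\big(C_2N^{b_2}\ell^{-2}\B_N(I')\big)\qquad\text{for all }j .
\]
Letting $j\to\infty$, we see that
\begin{equation}\label{moser}
Nv\le\log\big(C_2N^{b_2}\ell^{-2}\B_N(I')\big)\qquad\text{a.e.\ in }\{t<T,\ m\in I'_\ell,\ \rho>0\}.
\end{equation}
By the hypotheses and Lemma \ref{Lp},
\[
\B_N(I')\le1+P/K_*+\mathrm e^{4\tau N}\epsilon_1\ell^{16}.
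\]
Fix $N_*\ge\max\{1,8/(LK_*)\}$ such that $C_2N^{b_2}(2+P/K_*)\le\mathrm e^{\tau N/2}$ for all $N\ge N_*$. Choose
\[
\epsilon_1=\mathrm e^{-4\tau N_*},\qquad N=N_*+\frac4\tau\log\frac1\ell .
\]
Then $\B_N(I')\le2+P/K_*$ and $\ell^{-2}\le\mathrm e^{\tau N/2}$. Hence \eqref{moser} gives $v\le\tau$.
\end{proof}

\begin{proposition}[Interior Estimates]\label{int}
Assume \eqref{set}, and let $0<\ell\le1$. There exist $K_0,\epsilon_2>0$, which may also depend on $\ell$, such that:
\begin{enumerate}
\item[(a)] $\Sigma(I_\ell)\le K_0$;
\item[(b)] if $\langle\mathbf 1_{\{Z>(1-4\tau)K_*\}}\rangle_I\le\epsilon_2$, then $\Sigma(I_{2\ell})\le K_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K^j=(1-\tau)^{-j}K_*$ and $s_j=(P/(\epsilon_1K^j))^{1/16}$. Choose $j_0\ge1$ such that $\sum_{j>j_0}s_j\le\ell$, and put $K_0=K^{j_0}$. Since $\Sigma(I)<\infty$, there is $j_1>j_0$ with $\Sigma(I)\le K^{j_1}$. We apply Lemma \ref{red} successively for $j=j_1,j_1-1,\dots,j_0+1$, with the amplitude $K^j$ and the width $s_j$. Its smallness hypothesis holds by Lemma \ref{Lp}, and each application lowers the bound from $K^j$ to $K^{j-1}$. This proves (a).

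On $\{t<T,\ m\in I_\ell\}$, we now have $p\le C(K_0)$. Under the hypothesis of (b), it follows that
\[
\big\langle p\,\mathbf 1_{\{Z>(1-4\tau)K^j\}}\big\rangle_{I_\ell}\le C(K_0)\epsilon_2\qquad\text{for all }j\ge0 .
\]
Choose $\epsilon_2$ such that $C(K_0)\epsilon_2\le\epsilon_1K_*(\ell/j_0)^{16}$. Then $j_0$ further applications of Lemma \ref{red}, each with the width $\ell/j_0$, prove (b).
\end{proof}

\section{Stability of the Vacuum Boundary}\label{s5}

Let $\bar\rho$ be a star of radius $R$ and mass $M$. Since $\alpha<n-1$, its force $\bar g$ is bounded and continuous. The surface gravity is positive:
\[
g_0:=\bar g(R)=\int_{B_R}\frac{R-y_1}{|R\boldsymbol e_1-y|^{\alpha+2}}\,\bar\rho(y)\dd y>0 .
\]
The function $h'(\bar\rho)\simeq\bar\sigma^2$ is Lipschitz and vanishes at $r=R$. Hence we can fix $\Gamma\ge\sqrt{2g_0}$ such that
\begin{equation}\label{pv}
\bar\sigma(r)\le\tfrac14\Gamma\sqrt{(R-r)_+} .
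\end{equation}

\begin{proposition}\label{flow}
Let $r_*\in(0,R)$ and $\ve,\mathcal K_0>0$. There exists $\delta>0$ such that \eqref{C1}--\eqref{C2} hold for every flow with force $g$ that satisfies $\mathcal K\le\mathcal K_0$, \eqref{H2}, and
\begin{equation}\label{Hd}
\int_0^\infty A\big(|\rho-\bar\rho|+\rho u^2\big)\dd r\le\delta\quad\text{for a.e.\ }t,\qquad |g-\bar g|\le\delta\quad\text{for }r\ge r_* .
\end{equation}
Moreover, for each $m_0>0$, $Z$ is bounded on $\{m\ge m_0\}$ uniformly in time. This bound depends on the flow only through $\|Z(0,\cdot)\|_{L^\infty}$ and the bounds for $g$.
\end{proposition}

\begin{proof}
We may assume that $r_*+2\ve<R$ and $\delta\le1$. By \eqref{Hd},
\begin{equation}\label{mm}
|m(t,r)-\bar m(r)|\le\delta\qquad\text{for all }t,r .
\end{equation}
We divide the proof into five steps.

\smallskip\noindent
{\bf 1.} \emph{Interior estimate.} Let $J_0\subset(r_*,R)$ be a compact interval and $\ve'>0$. We claim that, if $\delta$ is small,
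\begin{equation}\label{inner}
Z\le\bar\sigma+\ve'\qquad\text{a.e.\ in }(0,\infty)\times J_0 .
\end{equation}
By compactness, it suffices to prove this in a neighbourhood of each $r_0\in J_0$. Put $\sigma_0=\bar\sigma(r_0)>0$ and $g_*=\|\bar g\|_{L^\infty}+1$. Choose $\tau\le\frac1{20}$ so small that
\[
K_*:=\frac{1+\tau}{1-4\tau}\,\sigma_0\le(1-\tau)\sigma_0+\ve' .
\]
Next choose an interval $J\subset(r_*,R)$, centred at $r_0$, such that $16g_*|J|\le\tau K_*^2$ and $|\bar\sigma-\sigma_0|\le\tau\sigma_0/2$ on $J$. Finally, choose $\ell\le1$ such that $\bar m(J)$ contains $[\bar m(r_0)-4\ell,\bar m(r_0)+4\ell]$, and let
\[
I=[\bar m(r_0)-3\ell,\ \bar m(r_0)+3\ell].
\]
For $\delta\le\frac12\min\{\ell,\tau\sigma_0\}$, conditions \eqref{set} follow from \eqref{mm}, \eqref{Hd}, and \eqref{H2}.

Suppose that $r\in J$ and $Z>(1-4\tau)K_*=(1+\tau)\sigma_0$. Then either $|u|\ge\tau\sigma_0/4$ or $\sigma\ge\bar\sigma+\tau\sigma_0/4$. In both cases, $\rho\le C(\rho u^2+|\rho-\bar\rho|)$. Therefore
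\[
\langle\mathbf 1_{\{Z>(1-4\tau)K_*\}}\rangle_I\le C\delta
\]
for every $T$. For small $\delta$, Proposition \ref{int}(b) gives $Z\le K_*\le\bar\sigma+\ve'$ a.e.\ on $\{m\in I_{2\ell}\}$, for all time. By \eqref{mm}, this set contains all $(t,r)$ with $|\bar m(r)-\bar m(r_0)|<\ell/2$. This proves \eqref{inner}.

\smallskip\noindent
{\bf 2.} \emph{The barriers.} Fix $\theta\in(0,\frac{\gamma_1-1}2)$, so that $\theta\sigma\le c\le\sigma$ for small $\sigma$. For a new small parameter $\ell\in(0,\ve)$, set
\[
K=\Gamma\sqrt\ell,\qquad r_1=R-\ell,\qquad r_2=r_1+\frac{6K^2}{g_0},\qquad v_0=\frac{\theta K}8 .
\]
For $r\ge r_1$, define
\[
k^+=K-\frac{g_0}{2K}\big(\min\{r,r_2\}-r_1\big),\qquad k^-=K+\frac{2g_0}{\theta K}(r_2-r)_+ .
\]
Then $k^+\le K\le k^-\le13K/\theta$. Since $\Gamma^2\ge2g_0$, we also have $k^+\ge K/2$ on $[r_1,R+\ell]$. Let
\[
v=\max\{w-k^+,\ -z-k^-\}.
\]
For $r\ge r_2$, we have $2v\ge2\sigma-k^+-k^-\ge K$. Hence
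\begin{equation}\label{conf}
v\le v_0\quad\Longrightarrow\quad r<r_2\ \text{ and }\ Z\le14K/\theta .
\end{equation}

We fix $\ell$ so small that $r_2\le R+\ve/2$, $14K/\theta\le\min\{\ve,1\}$, and $|\bar g-g_0|\le g_0/16$ on $[r_1,r_2]$. We also require that
\[
\theta\sigma\le c\le\sigma\quad\text{and}\quad\frac{n-1}{r_1}\,c|u|\le\frac{g_0}8\qquad\text{whenever }Z\le14K/\theta .
\]
We then apply Step 1 with $J_0=[r_*+\ve,R-\ell/2]$ and $\ve'=\min\{\ve,K/4\}$. We also take $\delta\le\min\{\ell,K/4,g_0/16,\bar m(r_1)/2\}$. By \eqref{inner}, \eqref{H2}, and \eqref{pv},
\begin{equation}\label{bdry}
v\le0\quad\text{for }r_1<r<R-\ell/2,\ t>0,\qquad\text{and}\qquad v\le0\quad\text{for }r>r_1,\ t=0,\ \rho_0>0 .
\end{equation}

\smallskip\noindent
{\bf 3.} \emph{The sign of $\beta^\pm$.} Consider a point where $r>r_1$, $\rho>0$, and $v\le v_0$. By \eqref{conf} and \eqref{d}, we have $\fd=0$ and $|g-g_0|\le g_0/8$ there. By \eqref{y}, $0\le c-cy_\nu\le C/\nu$. Thus \eqref{beta} gives
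\[
\beta^\pm\le\frac{g_0}8\mp g-(u\pm c)k_r^\pm+\frac C\nu .
\]
Since $u+c\le w\le K+v_0\le\frac98K$, we obtain
\[
\beta^+\le g_0\Big(\frac18-\frac78+\frac9{16}\Big)+\frac C\nu<0\qquad\text{for large }\nu .
\]
Suppose in addition that $-z-k^-\ge-v_0$. Then $z\le-K+v_0$ and $u=\frac12(w+z)\le\frac12(k^+-k^-)+v_0\le v_0$. Therefore
\[
u-c\le u-\theta\sigma=\theta z+(1-\theta)u\le-\theta K+v_0=-\tfrac78\theta K,
\]
and
\[
\beta^-\le g_0\Big(\frac18+\frac98-\frac74\Big)+\frac C\nu<0\qquad\text{for large }\nu .
\]
If instead $-z-k^-<-v_0$, then $X^-_\nu\le\mathrm e^{-\nu v_0}$ by \eqref{phi}. We conclude that, for large $\nu$,
\begin{equation}\label{sign}
\nu X^\pm_\nu\beta^\pm\le C\qquad\text{wherever }r>r_1,\ \rho>0,\ v\le v_0,
\end{equation}
with $C$ independent of $\nu$.

\smallskip\noindent
{\bf 4.} \emph{The maximum principle.} Fix $T$, and let $\Omega=\{t<T,\ r>r_1,\ \rho>0\}$. By \eqref{mm} and Definition \ref{def}(c), the flow is bounded in $\Omega$. Hence there is $C_T>0$ such that $\beta^\pm\le C_T$ in $\Omega$ for all $\nu\ge1$.

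Assume that $v\le v_0$ a.e.\ in $\Omega\cap\{t<T_1\}$ for some $T_1\in[0,T)$. This is trivially true for $T_1=0$. We use \eqref{W} with $k^\pm$ replaced by $k^\pm+C_T(t-T_1)_+$, and denote the new weights by $\tilde X_\nu^\pm$. The right-hand side of \eqref{W} is then nonpositive for $t>T_1$. For $t<T_1$, it is at most $CA\rho$ by \eqref{sign}.

We test with a Lipschitz function $\zeta(r)\ge0$ that vanishes for $r\le r_1$ and equals $1$ for $r\ge R-\ell/2$. A cutoff at infinity is harmless, because the mass is finite. By \eqref{bdry}, $\tilde X^\pm_\nu\le1$ on the support of $\zeta'$, and also at $t=0$ where $\zeta\rho_0>0$. Therefore
\[
\int_0^T\!\!\int\zeta A\rho\,\tilde X^\pm_\nu\dd r\dd t\le C'
\]
with $C'$ independent of large $\nu$. We let $\nu\to\infty$ and use the lower bound in \eqref{phi}. Together with \eqref{bdry}, this gives
\[
v\le C_T(t-T_1)_+\qquad\text{a.e.\ in }\Omega .
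\]
Thus the assumption holds with $T_1$ replaced by $\min\{T,\ T_1+v_0/C_T\}$. After finitely many steps, $v\le v_0$ a.e.\ in $\Omega$.

Since $T$ is arbitrary, \eqref{conf} shows that, for all time,
\begin{equation}\label{outer}
\rho=0\quad\text{for }r>R+\ve/2,\qquad Z\le\ve\quad\text{for }r>r_1 .
\end{equation}
Together with \eqref{inner}, this proves \eqref{C2}.

\smallskip\noindent
{\bf 5.} \emph{Conclusion.} By \eqref{mm}, $r(t,\mathsf m)\ge\bar r((\mathsf m-\delta)_+)$. If $\mathsf m+\delta\le M$, then also $r(t,\mathsf m)\le\bar r(\mathsf m+\delta)$. Otherwise, $r(t,\mathsf m)\le R+\ve/2$ by \eqref{outer} and the continuity of $m$. The function $\bar r$ is uniformly continuous on $[0,M]$ and $\bar r(M)=R$. Hence \eqref{C1} holds for small $\delta$.

Finally, we may assume that $\bar m(r_*+\ve)+4\delta<M$. Then \eqref{C2} and \eqref{mm} bound $Z$ on $\{m>M-3\delta\}$. To treat $\{m_0\le m\le M-3\delta\}$, we apply Proposition \ref{int}(a) with
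\[
I=[m_0/2,\ M-2\delta],\qquad J=[r_-,R],\qquad \tau=\tfrac1{20},
\]
and with the width $\min\{m_0/2,\delta\}$. Here $r_->0$ is given by the last estimate in \eqref{m}, and $K_*$ is taken so large that \eqref{set} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upgrade}]
By \eqref{close} and \eqref{equiv}, $\mathcal K$ is bounded by a constant depending only on $\bar\rho$. By Lemma \ref{force}, $|g-\bar g|\le C\delta$ for $r\ge r_*$. Hence Proposition \ref{flow} applies.
\end{proof}

\begin{lemma}\label{var}
Let $\bar\rho$ be as in Theorem \ref{main}. For any $\delta>0$, there exists $\delta'>0$ such that \eqref{close} holds for every radial pair $(\rho,u)$ of mass $M$ with $E(\rho,u)\le\G(\bar\rho)+\delta'$.
\end{lemma}

\begin{proof}
The kinetic energy is at most $\delta'$, since $\G(\rho)\ge\G(\bar\rho)$. Let $\varrho_j$ be a minimizing sequence of radial densities. By (V) and uniqueness, along a subsequence, $\varrho_j-\bar\rho(\cdot-x_j)\to0$ in $L^1\cap L^{\frac{n+\alpha}n}$ for some $x_j\in\R^n$. Since $\varrho_j$ and $\bar\rho$ are even, the same is true with $-x_j$ in place of $x_j$. This forces $x_j\to0$.

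Thus $\varrho_j\to\bar\rho$ in these spaces, and the potential energies converge. It follows that $\int h(\varrho_j)\dd x\to\int h(\bar\rho)\dd x$, so that $h(\varrho_j)\to h(\bar\rho)$ in $L^1$ by Scheff\'e's lemma. By \eqref{equiv}, $\varrho_j\to\bar\rho$ in $L^{\gamma_2}$. The lemma follows by contradiction.
\end{proof}

Lemma \ref{var}, Definition \ref{def}(a), Lemma \ref{force}, and Proposition \ref{flow} prove all assertions of Theorem \ref{main} except for existence.

\section{Existence of Entropy Solutions}\label{s6}

The solutions of \cite{CCCY2} are limits of Navier--Stokes flows and are not known to satisfy \eqref{lax}. We therefore use a different approximation.

\subsection{Weak Entropies}\label{s61}
We recall three facts about the planar isentropic Euler equations. They are due to \cite{DiP,LPT,LPS} for polytropic gases and to Chen--LeFloch \cite{CL1,CL2} for general pressure laws. For the form \eqref{P2} of the hypotheses, see \cite{CHLWW} and \cite[\S6]{CCCY2}.

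\begin{itemize}
\item[(E1)] The entropy kernel divided by $\rho$ is an even probability density $F_\sigma$ supported in $[-\sigma,\sigma]$. For smooth $\psi$, the functions
\[
H^\psi=\int\psi(u+\xi)F_\sigma(\xi)\dd\xi,\qquad Q^\psi=\int_0^\sigma\rho c\,H^\psi_u\dd\sigma'
\]
satisfy $Q^\psi_u=\rho cH^\psi_\sigma$. The pair $\eta^\psi=\rho H^\psi$, $q^\psi=u\eta^\psi+Q^\psi$ is a weak entropy pair.
\item[(E2)] For data with $Z\le K$, there is a global solution with $Z\le K$ that satisfies $\eta_t+q_x\le0$ for all convex weak entropies. It is a limit of Lax--Friedrichs approximations. In particular, it can be chosen with $\rho$ even and $u$ odd if the data have this symmetry.
\item[(E3)] Consider a sequence with $Z$ uniformly bounded on an open set, such that $\eta^\psi_t+q^\psi_x$ is precompact in $H^{-1}_{\rm loc}$ for all $\psi\in C_c^2(\R)$. Then $(\rho,\rho u)$ converges a.e.\ along a subsequence.
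\end{itemize}

The choices $\psi(s)=1,\ s,\ s^2/2,\ \mathrm e^{\pm\nu s}$ give the mass, the momentum, the mechanical energy, and the Lax pairs.

If $\psi$ is convex, then so is $\eta^\psi$. To see this, note that for $f\ge0$,
\[
(\partial_\sigma\mp\partial_u)(\rho cH^f\pm Q^f)=(\rho c)_\sigma H^f\ge0 .
\]
Hence $|Q^f|\le\rho cH^f$. The Hessian of $H^\psi$ in the variables $(1/\rho,u)$ has the diagonal entries $(\rho c)^2H^{\psi''}$ and $H^{\psi''}$, and the off-diagonal entry $-Q^{\psi''}$. It is therefore nonnegative, which is equivalent to the convexity of $\eta^\psi$ in $(\rho,\rho u)$.

\subsection{Approximate Solutions}
Let $a\in(0,1)$. We place a wall at $r=a$, regularize the kernel, and add a force that slows down fast infall:
\[
\Phi^a(x)=-\frac{(|x|^2+a^2)^{-\alpha/2}}\alpha,\qquad g^a=\partial_r\Phi^a*\rho,\qquad \fd^a=\frac{n-1}r\,c\,\Big(-u-\frac1a\Big)_+ .
\]
The density is extended by zero for $r<a$. The data are $(\lambda_a\rho_0,u_0)\mathbf 1_{\{r>a\}}$, where $\lambda_a\to1$ is chosen so that the mass is $M$. Let $E^a$ denote the energy with the kernel $\Phi^a$.

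\begin{lemma}\label{approx}
There is a global solution of mass $M$, with these data, that is bounded and has bounded support on bounded time intervals. For every convex $\psi\in C^1(\R)$, it satisfies, in $\{r>a\}$,
\begin{equation}\label{ent}
(A\eta^\psi)_t+(Aq^\psi)_r=A'(Q^\psi-uQ^\psi_u)-A\rho(g^a-\fd^a)H^\psi_u-\mu^\psi,
\end{equation}
where $\mu^\psi\ge0$ is a measure and the initial data are included. With $\mu^*=\mu^{s^2/2}$, we have, for a.e.\ $t>0$,
\begin{equation}\label{en}
E^a(t)+\mu^*\big([0,t)\times(a,\infty)\big)+\int_0^t\!\!\int A\rho|u|\fd^a\dd r\dd t'\le E^a(0).
\end{equation}
\end{lemma}

\begin{proof}
We use fractional steps on the line $x\in\R$, with $r=a+|x|$, $\rho$ even, and $u$ odd. On each time step of length $\Delta t$, we solve the planar equations by (E2). At the end of the step, for $x>0$, we apply the map
\[
(\rho,u)\longmapsto\Big(\rho\,\mathrm e^{-\Delta t(n-1)u/r},\ u+\Delta t(\fd^a-g^a)\Big)
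\]
and extend by symmetry. Here $g^a$ is truncated at $\pm M\|\nabla\Phi^a\|_{L^\infty}$.

To first order, this map changes $\sigma$ by $-\Delta t\,\frac{n-1}rcu$. For $u<-1/a$, the force $\fd^a$ decreases $|u|$. Altogether, $Z$ increases by at most
\[
\Delta t\Big(\frac{n-1}r\,\frac ca+\|g^a\|_{L^\infty}\Big)+O(\Delta t^2)\le C_a\Delta t\,(1+Z)+O(\Delta t^2),
\]
where the error is uniform for bounded $Z$. The planar steps do not increase $\sup Z$. Hence $Z$ and the supports are bounded on bounded time intervals, uniformly as $\Delta t\to0$.

For smooth convex $\psi$, the planar steps dissipate $\eta^\psi$, and each source step changes it by
\[
-\Delta t\Big(\frac{n-1}r\,u\,(\eta^\psi+Q^\psi_u)+\rho(g^a-\fd^a)H^\psi_u\Big)+o(\Delta t)\qquad\text{for }x>0 .
\]
Since every $C^2$ function is a difference of convex ones, the entropy productions are locally bounded measures. They are also bounded in $W^{-1,\infty}$, so they are precompact in $H^{-1}_{\rm loc}$ by Murat's lemma. By (E3), $U=(\rho,\rho u)$ converges a.e.\ along a subsequence.

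The sources are evaluated at the piecewise constant function $\tilde U$ whose value on each time step is the state at the end of the planar step. By the equations, $\tilde U$ has the same weak limit as $U$. On each step, its integrated mechanical energy is at most that of $U$. Since this energy is strictly convex for $\rho>0$, $\tilde U$ also converges in measure. We may therefore pass to the limit in the sources. Multiplying by $A$ gives \eqref{ent}, which extends to convex $C^1$ functions by approximation.

For $\psi=1$ and $\psi=s^2/2$, we may test on the whole line with even functions, so there is no flux through the wall. Thus the mass is conserved, and the truncation of $g^a$ is inactive. The continuity equation gives
\[
\frac{\mathrm d}{\mathrm dt}\,\frac12\int\rho\,\Phi^a*\rho\dd x=\int A\rho ug^a\dd r .
\]
Adding this to the energy balance and using $u\fd^a\le0$, we obtain \eqref{en}.
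\end{proof}

\subsection{Passage to the Limit}

\begin{proof}[Proof of Theorem \ref{main}: existence]
Denote the solutions of Lemma \ref{approx} by $(\rho^a,u^a)$. We divide the proof into three steps.

\smallskip\noindent
{\bf 1.} \emph{Uniform bounds.} For small $a$, the approximate data satisfy \eqref{H2} with $2\delta$ in place of $\delta$. Since $\Phi_\alpha\le\Phi^a$, \eqref{en} gives
\begin{equation}\label{ena}
E(\rho^a,u^a)(t)\le E^a(0)\longrightarrow E(\rho_0,u_0)\qquad\text{as }a\to0 .
\end{equation}
Hence Lemma \ref{var} applies at a.e.\ time. We have $|\nabla\Phi^a|\le|x|^{-\alpha-1}$, and $\nabla\Phi^a\to\nabla\Phi_\alpha$ in $L^1+L^\infty$. By Lemma \ref{force}, $g^a$ is uniformly bounded away from the origin, and it is close to $\bar g$ for $r\ge r_*$.

Thus, after decreasing $\delta$, the pairs $(\rho^a,u^a)$ are flows to which Proposition \ref{flow} applies. Their supports are uniformly bounded, and $Z^a\le C(m_0)$ on $\{m^a\ge m_0\}$. By \eqref{en}, the mass of $\mu^*$ is uniformly bounded and
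\begin{equation}\label{dsmall}
\iint A\rho^a\fd^a\dd r\dd t\le Ca .
\end{equation}

\smallskip\noindent
{\bf 2.} \emph{The cubic estimate.} Let $\psi(s)=\frac12s|s|$. Both $\frac12s^2\pm\psi$ are convex, so \eqref{ent} holds for $\psi$ with $|\mu^\psi|\le\mu^*$. Since $F_\sigma$ is even and $\int\xi^2F_\sigma\dd\xi=2e$,
\[
uH^\psi\ge\tfrac12|u|^3,\qquad H^\psi_u=\int|u+\xi|F_\sigma\dd\xi\ge\int|\xi|F_\sigma\dd\xi\ge\frac{2e}\sigma .
\]
Hence $q^\psi\ge C^{-1}\rho Z^3$. Evenness also gives
\[
Q^\psi-uQ^\psi_u=\int_0^\sigma\rho c\int\xi\sgn(u+\xi)F_{\sigma'}(\xi)\dd\xi\dd\sigma'\ge0 .
\]
We test \eqref{ent} with a bounded nondecreasing function $\zeta(r)\ge0$ that vanishes near $r=0$. The geometric term and the term with $\fd^a$ have the same sign as the flux term $Aq^\psi\zeta'$. All other terms are controlled by the energy, the bound for $g^a$, and the mass of $\mu^*$. Therefore
\begin{equation}\label{cubic}
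\rho^a(Z^a)^3\quad\text{is bounded in }L^1_{\rm loc}\big([0,\infty)\times(0,\infty)\big).
\end{equation}

\smallskip\noindent
{\bf 3.} \emph{Convergence.} The functions $m^a$ are equicontinuous by \eqref{m} and the energy bound. Along a subsequence, they converge locally uniformly to a function $m$.

On compact subsets of $\{m>0\}$, $Z^a$ is uniformly bounded, and $\fd^a=0$ for small $a$. By \eqref{ent}, Murat's lemma, and (E3), a subsequence of $(\rho^a,\rho^au^a)$ converges a.e.\ in $\{m>0\}$. On $\{m=0\}$, the density $\rho^a$ tends to zero in $L^1_{\rm loc}$. By \eqref{cubic} and H\"older's inequality, so do $\rho^au^a$ and $\rho^a(u^a)^2+p(\rho^a)$.

The limit $(\rho,u)$ has mass $M$ and enclosed mass $m$, and $\rho^a\to\rho$ in $L^1((0,T)\times\R^n)$ for all $T$. Hence $g^a\to\partial_r\Phi_\alpha*\rho$ locally in measure, and boundedly away from the origin. Using also \eqref{dsmall}, we pass to the limit in \eqref{rad} for $r>0$, and in \eqref{lax} on $\{m>0\}$. Definition \ref{def}(c) and \eqref{K} follow from Step 1.

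Finally, along a further subsequence, $\rho^a(t)\to\rho(t)$ in $L^{\frac{2n}{2n-\alpha}}$ for a.e.\ $t$, by interpolation. The potential energies then converge by the Hardy--Littlewood--Sobolev inequality. The energy inequality follows from \eqref{ena} and Fatou's lemma.
\end{proof}

\appendix
\section{Two Auxiliary Inequalities}

\begin{lemma}[Bound for the Radial Force]\label{force}
Let $0<\alpha<n-1$, $\gamma_2>1$, and $\gamma_2(n-1-\alpha)>1$. For every $r_0>0$ and every radial function $f$,
\[
\sup_{|x|\ge r_0}\int_{\R^n}\frac{|f(y)|}{|x-y|^{\alpha+1}}\dd y\le C(r_0)\big(\|f\|_{L^1}+\|f\|_{L^{\gamma_2}}\big).
\]
\end{lemma}

\begin{proof}
The region $|x-y|\ge r_0/2$ contributes at most $C\|f\|_{L^1}$. Choose $s\ge0$ with $\alpha+2-n<s<1-1/\gamma_2$. On the sphere $|y|=\lambda$,
\[
|x-y|^{-\alpha-1}\le\big||x|-\lambda\big|^{-s}|x-y|^{-(\alpha+1-s)} .
\]
Since $\alpha+1-s<n-1$, the last factor has uniformly bounded integral over the part of this sphere where $|x-y|<r_0/2$. The remaining region therefore contributes at most
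\[
C\int_{||x|-\lambda|<r_0/2}\big||x|-\lambda\big|^{-s}|f(\lambda)|\dd\lambda\le C\|f\|_{L^{\gamma_2}(\R^n)},
\]
by H\"older's inequality and $\lambda\ge r_0/2$.
\end{proof}

\begin{lemma}[Interaction Inequality]\label{bony}
For $i=1,2$, let $B_i=(\eta_i,q_i)\in L^\infty(\R^2)$ have compact support, with $\eta_i\ge0$. Suppose that $\dv B_i\le f_i$ for finite measures $f_i\ge0$. Then
\[
\Big|\iint(\eta_1q_2-\eta_2q_1)\dd r\dd t\Big|\le8\|f_1\|\,\|f_2\| .
\]
\end{lemma}

\begin{proof}
By mollification, we may assume that the fields are smooth. The function $\mu_i=\dv B_i$ has integral zero, so $\|\mu_i\|_{L^1}\le2\|f_i\|$. Moreover, $\int\eta_i(t,r)\dd r\le\|\mu_i\|_{L^1}$ for all $t$. With $Y(t,r)=\int_{-\infty}^r\eta_1(t,s)\dd s$, we have
\[
\frac{\mathrm d}{\mathrm dt}\int Y\eta_2\dd r=\int(\eta_1q_2-\eta_2q_1)\dd r+\int Y\mu_2\dd r+\int\eta_2\int_{-\infty}^r\mu_1\dd s\dd r .
\]
We integrate over $t\in\R$. The left-hand side gives zero, and each of the last two terms gives at most $\|\mu_1\|_{L^1}\|\mu_2\|_{L^1}$ in absolute value.
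\end{proof}

\end{document}
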